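\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Measure rigidity for very sparse semigroups]{Measure rigidity without entropy for very sparse semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the measure rigidity predicted by Furstenberg, with no entropy assumption, for every multiplicative semigroup of $\N$ containing a set of pairwise coprime integers which has at least $(\log\log X)^{30}$ members up to $X$ for all large $X$. That is, the only non-atomic probability measure on the circle invariant under such a semigroup is Lebesgue measure. The semigroup may have only $\exp(O((\log\log X)^{31}))$ elements up to $X$, whereas the theorem of Einsiedler and Fish requires a positive power of $X$.
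As an application we upgrade Furstenberg's Diophantine result, for these semigroups, from density to equidistribution at every irrational number which is not a Liouville number.
\end{abstract}
\maketitle

\section{Introduction}
Write $\T=\mathbb{R}/\Z$ and $T_s(x)=sx \bmod 1$. The study of the joint action of several maps $T_s$ starts with a theorem of H.~Furstenberg.
\begin{thm*}[Furstenberg \cite{F}]
If $a,b\ge 2$ are multiplicatively independent integers and $x$ is irrational, then $\{a^nb^mx: n,m\in\N\}$ is dense in $\T$.
\end{thm*}
Its counterpart for measures is open. A semigroup $\Sigma\subset\N$ is \emph{non-lacunary} if it contains two multiplicatively independent integers.
\begin{conj*}[Furstenberg]
Let $\Sigma\subset\N$ be a non-lacunary multiplicative semigroup. An ergodic $\Sigma$-invariant Borel probability measure on $\T$ is either finitely supported or the Lebesgue measure.
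\end{conj*}
D.~Rudolph \cite{R} and A.~Johnson \cite{J} proved the conclusion when some $T_s$, $s\in\Sigma$, has positive entropy, and B.~Host \cite{Host} found a pointwise version. The conjecture is therefore a statement about zero entropy. To our knowledge, the best published result which makes no further assumption on the measure is the following.
\begin{thm*}[Einsiedler--Fish \cite{EF}]
The conjecture holds for $\Sigma$ if there is $\alpha>0$ such that $|\Sigma\cap[1,X]|\ge X^{\alpha}$ for all large $X$.
\end{thm*}
The proof shows that such a semigroup is large enough to force positive entropy. The semigroup generated by $a$ and $b$ has only about $(\log X)^2$ elements up to $X$, so the gap between this theorem and the conjecture is exponential.

For density there is no such gap. Building on the work of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}, A.~Katz \cite{Katz} obtained the conclusion of Furstenberg's theorem for sequences with barely more than $\log X$ terms up to $X$. In this paper we bring measure rigidity down to semigroups whose counting function is quasi-polynomial in $\log X$.

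\begin{defn*}
A sequence of integers $1<g_1<g_2<\cdots$ is \emph{admissible} if its terms are pairwise coprime and $\log\log g_i\le i^{1/30}$ for all large $i$.
\end{defn*}

\begin{thm}\label{thm:main}
Let $\{g_i\}$ be an admissible sequence, and let $\mu$ be a Borel probability measure on $\T$ which is invariant under every $T_{g_i}$. Then $\mu$ is a convex combination of the Lebesgue measure and an atomic measure carried by the rational points. In particular, Furstenberg's conjecture holds for every semigroup containing an admissible sequence.
\end{thm}

For example, for each large $i$ take a prime $g_i$ between $\frac12\exp\exp(i^{1/30})$ and $\exp\exp(i^{1/30})$. These primes generate a semigroup with
\[
|\Sigma\cap[1,X]|\le\exp\big(O((\log\log X)^{31})\big),
\]
which should be compared with $\exp(O(\log\log X))$ for a finitely generated semigroup.

Our second theorem is the corresponding Diophantine statement. For large $X$ put $R=\lfloor(\log\log X)^2\rfloor$ and
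\[
F_X=\big\{g_1^{a_1}\cdots g_R^{a_R} : a_i\ge0,\ g_i^{a_i}\le X \text{ for all } i\big\}.
\]
This set has at most $\exp(O((\log\log X)^3))$ elements.

\begin{thm}\label{thm:equi}
Let $\{g_i\}$ be an admissible sequence, and let $x$ be an irrational number which is not a Liouville number. Then for every continuous function $f$ on $\T$,
\[
\lim_{X\to\infty}\frac1{|F_X|}\sum_{s\in F_X}f(sx)=\int_0^1f(y)\,dy .
\]
\end{thm}

We also obtain cancellation in exponential sums over subgroups of $(\Z/q\Z)^\times$ which contain the first $(\log\log q)^2$ terms of the sequence (Corollary~\ref{cor:subgroups}), and a classification of the ergodic measures on $\T^d$ (Corollary~\ref{cor:torus}).

Theorem~\ref{thm:main} does not settle the conjecture, since it says nothing about finitely generated semigroups. It also does not contain the theorem of Einsiedler and Fish, which needs no coprimality. We have not tried to optimize the exponent $30$.

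The proof never shows that the entropy is positive, and it does not use the Rudolph--Johnson theorem. It follows the \emph{local information} $-\log\mu(B(x,e^{-n}))$ along a random backward orbit. Suppose that $\mu$ has a non-zero Fourier coefficient. Then a suitable average of characters stays large along the orbit with positive probability, and the set where it is large cannot contain a \emph{cube} $\{y+\sum_{i\in A}a_i/Q_i: A\subset\{1,\dots,k\}\}$ with pairwise coprime $Q_i$. On the other hand, coprime multipliers erase essentially disjoint parts of the local information. We deduce from this that the information cannot grow by rare large jumps, and that gradual growth produces cubes. Hence it stays bounded by $O((\log n)^{25})$, which is too little for a non-atomic measure.

Several ingredients have predecessors. The use of points whose difference is $a/Q$, with $Q$ in the semigroup, goes back to \cite{Host} and is central in \cite{BLMV,Katz}. The counting in Proposition~\ref{prop:lower} is that of \cite{EF}. The near independence of different multipliers is a finite-scale analogue of the product structure of leafwise measures found by Einsiedler and Katok \cite{EK}. We obtain it by a telescoping argument of the kind used in correlation rounding \cite{RT}. Cubes are found with a theorem of Erd\H{o}s \cite{E}.

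There has been other recent work on zero entropy. M.~Hochman \cite{Ho} proved that for multiplicatively independent $a,b$, almost every point of a non-atomic ergodic $T_a$-invariant measure has a dense $T_b$-orbit. P.~Burton and K.~Juschenko \cite{BJ} derived constraints on the entropy at finite resolution of possible counterexamples to the conjecture. Concerning Theorem~\ref{thm:equi}, an example of F.~Nazarov in \cite{EF} shows that $\Sigma x$, listed in the increasing order of $\Sigma$, need not be equidistributed even when $\Sigma$ has positive density.

\section{Concentration near rational points.}\label{sec:rational}
From now on we fix an admissible sequence, and $\Sigma$ denotes the semigroup, containing $1$, which it generates. A measure is \emph{invariant} if it is a Borel probability measure on $\T$ invariant under $T_s$ for all $s\in\Sigma$. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to the nearest integer, and $B(x,\rho)$ for the closed ball in $\T$.

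\begin{defn}
For $\ell>0$ and $D\ge0$, let $L(\ell,D)$ be the set of $x\in\T$ within distance $e^{-\ell}$ of a rational number with denominator at most $e^D$. Thus $L(\ell,0)=\{x:\|x\|\le e^{-\ell}\}$.
\end{defn}

\begin{lem}\label{lem:coprime}
Let $u\ge2$, let $\xi_1,\dots,\xi_u$ be pairwise coprime integers in $[e^a,e^b]$, and let $\ell\ge2b+2D+1$. If $\xi_ix\in L(\ell,D)$ for every $i$, then $x\in L(\ell+a,\frac{u}{u-1}D)$.
\end{lem}
\begin{proof}
Regard $x$ as a real number. For each $i$ there is a rational $\rho_i$ such that $|x-\rho_i|\le e^{-\ell}/\xi_i$ and $\xi_i\rho_i$ has denominator at most $e^D$. The $\rho_i$ have denominators at most $e^{D+b}$ and differ by at most $2e^{-\ell}<e^{-2D-2b}$, so they are all equal. Let $d$ be their denominator. Then $d\le e^D\gcd(d,\xi_i)$ for each $i$, and $\prod_i\gcd(d,\xi_i)$ divides $d$. Hence $d^u\le e^{uD}d$.
\end{proof}

Let $\ell$ be large and $r\le(\log\ell)^4$. By admissibility, each of $g_1,\dots,g_r$ has a power $\xi_i$ in $[e^{\ell/8},e^{\ell/4}]$. By the lemma, every probability measure $\nu$ satisfies
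\begin{equation}\label{eq:step}
\frac1r\sum_{i=1}^r\nu\big(T_{\xi_i}^{-1}L(\ell,D)\big)\le\nu\Big(L\big(\tfrac98\ell,\tfrac{u}{u-1}D\big)\Big)+\frac{u-1}r
\end{equation}
for all $u\ge2$ and $0\le D\le\ell/5$.

\begin{lem}\label{lem:liouville}
If $\mu$ is invariant and non-atomic, then $\mu(L(\ell,\ell/10))\to0$ as $\ell\to\infty$.
\end{lem}
\begin{proof}
Apply \eqref{eq:step} successively at $\ell_i=(9/8)^i\ell$, $i\ge0$, with $r=\lfloor(\log\ell_i)^4\rfloor$ and $u=\lceil(\log\ell_i)^2\rceil+1$, starting from $D=\ell/10$. We have $\sum_i(\log\ell_i)^{-2}=O(1/\log\ell)$, so for large $\ell$ the parameter $D$ never exceeds $\ell/5$. By invariance we get, for every $i$,
\[
\mu(L(\ell,\ell/10))\le\mu(L(\ell_i,\ell/5))+O(1/\log\ell).
\]
As $i\to\infty$ the sets $L(\ell_i,\ell/5)$ decrease to a finite set, which has measure zero.
\end{proof}

\begin{defn}[Local information]
For an invariant measure $\mu$ and $n\ge0$ put
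\[
I(x,n)=-\log\mu\big(B(x,e^{-n})\big).
\]
\end{defn}
This function is non-negative, finite almost everywhere, and non-decreasing in $n$. Since $T_s$ maps $B(x,\rho)$ into $B(sx,s\rho)$, invariance gives
\begin{equation}\label{eq:mono}
I(sx,n-\log s)\le I(x,n)\qquad(s\in\Sigma,\ s\le e^n).
\end{equation}

\begin{prop}\label{prop:lower}
If $\mu$ is invariant and non-atomic, then
\[
\mu\{x: I(x,2^{j+2})\le j^{26}\}\to0\qquad\text{as } j\to\infty.
\]
\end{prop}
\begin{proof}
Let $j$ be large, $n=2^{j+2}$ and $r=j^{27}$. The $2^r$ products $s$ of subsets of $\{g_1,\dots,g_r\}$ are distinct, and they satisfy $\log s\le D:=r\exp(j^{9/10})$. Note that $D\le2^j/10$. If $I(x,n)\le j^{26}$, then by \eqref{eq:mono} each ball $B(sx,e^{D-n})$ has measure at least $\exp(-j^{26})>2^{-r}$. Two of these balls must meet, so $\|(s-s')x\|\le2e^{D-n}$ for some $s\ne s'$. Thus $x\in L(2^j,2^j/10)$, and Lemma~\ref{lem:liouville} applies.
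\end{proof}

\section{Growth of information on sets without cubes.}\label{sec:growth}
In this section $\mu$ is any invariant measure and $j$ is a large integer, called the \emph{level}. How large $j$ must be depends only on the sequence $\{g_i\}$ and on the integer $k$ below. Put
\begin{gather*}
N=2^j,\qquad m=j^6,\qquad \lambda=j^{13},\qquad K=j^{25},\qquad r=j^{27},\\
w=N/m,\qquad n_t=2N+tw .
\end{gather*}
Thus $n_t$ moves from $2^{j+1}$ to $2^{j+2}$ as $t$ goes from $0$ to $2m$. Note that $K=m^2\lambda$.

Split $\{g_i\}$ into consecutive blocks $G_1,G_2,\dots$ with $|G_j|=j^{27}$. The indices in $G_j$ are at most $j^{28}$, so $\log g\le\exp(j^{14/15})\le\sqrt N$ for $g\in G_j$. For $q\in\{m,m^2\}$, let $\cP(q)$ consist of the largest power of $g$ not exceeding $e^{N/q}$, for each $g\in G_j$. This is a set of $r$ pairwise coprime elements of $\Sigma$, and
\begin{equation}\label{eq:size}
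\frac N{2q}\le\frac Nq-\sqrt N\le\log Q\le\frac Nq\qquad(Q\in\cP(q)).
\end{equation}
We abbreviate $\cP=\cP(m)$.

\begin{defn}[Cube]
A set $E\subset\T$ \emph{contains a $(k,n)$-cube of level $j$} if there are distinct $Q_1,\dots,Q_k\in\cP$, integers $a_i$ with $Q_i\nmid a_i$, and $y\in\T$, such that each of the points
\[
y+\sum_{i\in A}\frac{a_i}{Q_i},\qquad A\subset\{1,\dots,k\},
\]
is within distance $e^{-n}$ of a point of $E$.
\end{defn}

We measure the growth of information on a logarithmic scale, by
\[
J(x,n)=\log\Big(1+\frac{I(x,n)}K\Big),\qquad\Phi(n)=\int J(x,n)\,d\mu(x).
\]
The following estimate is the core of the paper.

\begin{thm}\label{thm:growth}
For every $k\ge1$ there is $C_k$ such that the following holds for all large $j$. Let $E_1,\dots,E_{2m}$ be Borel sets such that $E_t$ contains no $(k,n_t)$-cube of level $j$. Then
\[
\sum_{t=1}^{2m}\frac1r\sum_{Q\in\cP}\int_{E_t}\big(J(x,n_t)-J(Qx,n_{t-1})\big)\,d\mu(x)\le\frac{C_k}{j^2}.
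\]
\end{thm}
The integrand is non-negative, by \eqref{eq:mono} and \eqref{eq:size}.

\subsection{Submodularity.}
We first compare balls with the cells of a partition. Let $M\in[e^n,2e^n]$ be an integer, and call the intervals $[z/M,(z+1)/M)$ \emph{cells}. For $Q\in\Sigma$ with $Q\mid M$ and $Q\le e^n$, put
\[
p_Q(x)=\mu\{y:\lfloor My\rfloor\equiv\lfloor Mx\rfloor \bmod M/Q\}.
\]
In particular $p_1(x)$ is the measure of the cell containing $x$.

\begin{lem}\label{lem:grid}
For every $v>0$, outside a set of measure at most $5e^{-v}$,
\[
I(Qx,n-\log Q)\le-\log p_Q(x)\le I(Qx,n-\log Q)+v .
\]
The first inequality holds everywhere, and $\int I(x,n)\,d\mu\le n+1$.
\end{lem}
\begin{proof}
Divide $\T$ into $M/Q$ equal intervals. By invariance, $p_Q(x)$ is the measure of the interval containing $Qx$. Its length lies between $\rho/2$ and $\rho$, where $\rho=Qe^{-n}$. So it is contained in $B(Qx,\rho)$, and this ball is covered by the interval together with two neighbors on each side. As $Qx$ has law $\mu$, the integral of $\mu(B(Qx,\rho))/p_Q(x)$ is at most $5$, and Markov's inequality applies. Finally, $\int-\log p_1\,d\mu\le\log M$, and we may take $M=\lceil e^n\rceil$.
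\end{proof}

We record a consequence. Let $n\le4N$, let $x$ be a random point with law $\mu$, and let $F$ be an event with $\PP(F)\le p$, where $p\ge2^{-j}$. Then
\begin{equation}\label{eq:rare}
\EE\big[J(x,n)1_F\big]\le4jp .
\end{equation}
Indeed, $J\le3j$ where $I\le8^j$, and $J\le3j\,8^{-j}I$ elsewhere, while $\EE I\le5N$.

Given $n\in[N,4N]$ and $A\subset\cP(q)$ with $|A|\le q$, write $Q_A$ for the product of the elements of $A$. Then $Q_A\le e^N$. Put
\[
I_A=I(Q_Ax,n-\log Q_A),\qquad J_A=J(Q_Ax,n-\log Q_A),\qquad b_Q=I_\emptyset-I_{\{Q\}} .
\]
By \eqref{eq:mono}, $I_A$ and $J_A$ decrease as $A$ increases. The quantity $b_Q\ge0$ is the information erased by $Q$. Call $x$ \emph{regular} (for $n$ and $q$) if
\begin{equation}\label{eq:submod}
I_{A\cup B}+I_{A\cap B}\le I_A+I_B+\lambda
\end{equation}
for all $A,B\subset\cP(q)$ with $|A\cup B|\le q$. At a regular point, induction on $|A|$ gives
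\begin{equation}\label{eq:superadd}
I_\emptyset-I_A\ge\sum_{Q\in A}b_Q-|A|\lambda\qquad(|A|\le q).
\end{equation}

\begin{lem}\label{lem:regular}
For $n\in[N,4N]$ and $q\in\{m,m^2\}$, the irregular points have measure at most $2^{-j}$.
\end{lem}
\begin{proof}
Let $Q,Q'\in\Sigma$ be coprime with $QQ'\le e^n$, and choose $M\in[e^n,2e^n]$ divisible by $QQ'$. The cells in one residue class modulo $M/(QQ')$ are indexed by $\Z/Q\Z\times\Z/Q'\Z$. The two marginals of the conditional measure on this class are $p_{Q'}/p_{QQ'}$ and $p_Q/p_{QQ'}$. So the sum of $p_Qp_{Q'}$ over the cells of the class is $p_{QQ'}^2$, and therefore
\[
\int\frac{p_Q\,p_{Q'}}{p_1\,p_{QQ'}}\,d\mu\le1 .
\]
By Markov's inequality and Lemma~\ref{lem:grid} with $v=\lambda/3$, we have
\[
I(x,n)+I(QQ'x,n-\log QQ')\le I(Qx,n-\log Q)+I(Q'x,n-\log Q')+\lambda
\]
outside a set of measure $11e^{-\lambda/3}$. This argument is valid for every $n\ge\log QQ'$.

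Apply it at the point $Q_{A\cap B}x$, which has law $\mu$, with $n-\log Q_{A\cap B}$ in place of $n$, $Q=Q_{A\setminus B}$ and $Q'=Q_{B\setminus A}$. This gives \eqref{eq:submod} for one pair $(A,B)$. There are at most $(3r+1)^q=\exp(O(j^{12}\log j))$ pairs, and $\lambda=j^{13}$.
\end{proof}

\subsection{Large jumps are rare.}
We shall use repeatedly that, for $0\le\eta\le1/2$,
\begin{equation}\label{eq:logjump}
b_Q\le\eta(K+I_\emptyset)\quad\Longrightarrow\quad J_\emptyset-J_{\{Q\}}\le2\eta .
\end{equation}

\begin{lem}\label{lem:jumps}
Let $n\in[N,4N]$ and $q\in\{m,m^2\}$. If $x$ has law $\mu$, and $Q$ is independent of $x$ and uniform in $\cP(q)$, then
\begin{equation}\label{eq:jumps}
\PP\big(b_Q>(K+I_\emptyset)/q\big)\le2q/r .
\end{equation}
Moreover, for $N\le n'\le n\le4N$,
\begin{equation}\label{eq:lip}
0\le\Phi(n)-\Phi(n')\le6\,\frac{n-n'}N+\frac3{m^2}.
\end{equation}
\end{lem}
\begin{proof}
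Let $x$ be regular. Suppose that some $A$ with $|A|=q$ consists of elements with $b_Q>(K+I_\emptyset)/q$. Since $q\lambda\le K$, \eqref{eq:superadd} gives $I_\emptyset-I_A>I_\emptyset$. This is impossible, as $I_A\ge0$. So fewer than $q$ of the $r$ elements of $\cP(q)$ have this property, and \eqref{eq:jumps} follows from Lemma~\ref{lem:regular}.

Now take $q=m^2$. By \eqref{eq:rare}, \eqref{eq:logjump} and \eqref{eq:jumps},
\[
\EE\big[J_\emptyset-J_{\{Q\}}\big]\le\frac2{m^2}+\frac{8jm^2}r\le\frac3{m^2}.
\]
By invariance the left side equals $\Phi(n)-\EE\,\Phi(n-\log Q)$. As $\Phi$ is non-decreasing, \eqref{eq:size} gives $\Phi(n)-\Phi(n-N/(2m^2))\le3m^{-2}$. Iterating yields \eqref{eq:lip}.
\end{proof}

The bound \eqref{eq:jumps} is the place where having many coprime multipliers matters most. A level consists of $2m$ steps and $r$ is much larger than $m^2$, so a large jump is unlikely to occur anywhere in the level.

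\subsection{Different multipliers are nearly independent.}
From now on $q=m$. Fix $k$, and put
\[
\theta=\frac1{mj^2},\qquad\kappa=\frac1{2^{k+3}k}.
\]
For $U\subset\cP$ with $|U|=j^2$ and $Q\in U$, let
\[
\delta_Q=I_{\{Q\}}+I_{U\setminus\{Q\}}-I_\emptyset-I_U,\qquad\text{so that}\qquad I_{U\setminus\{Q\}}-I_U=b_Q+\delta_Q .
\]
We call $Q$ \emph{active} if $b_Q>\theta(K+I_\emptyset)$, and \emph{tangled} in $U$ if $\delta_Q>\kappa\theta(K+I_\emptyset)$.

Let $\PP_t$ and $\EE_t$ refer to the following experiment. We take $n=n_t$, a point $x$ with law $\mu$, an independent uniformly chosen $U\subset\cP$ with $|U|=j^2$, and a uniformly chosen $Q\in U$. Note that $Q$ is uniform in $\cP$.

\begin{lem}\label{lem:tangled}
We have $\sum_{t=1}^{2m}\PP_t(Q\text{ is tangled})\le16j^4/\kappa$.
\end{lem}
\begin{proof}
Put $V=U\setminus\{Q\}$, $u_A=K+I_A$ and $\Delta=J_{\{Q\}}+J_V-J_\emptyset-J_U$. From $(u_\emptyset-u_{\{Q\}})(u_\emptyset-u_V)\ge0$ we get $u_{\{Q\}}u_V\ge u_\emptyset(u_U+\delta_Q)$, that is,
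\[
e^{\Delta}\ge1+\delta_Q/u_U .
\]
If $Q$ is tangled, this gives $\Delta\ge\kappa\theta/2$. If $x$ is regular, then $\delta_Q\ge-\lambda$, and so $\Delta\ge\log(1-\lambda/K)\ge-2m^{-2}$. In all cases $\Delta\ge-J_\emptyset$. By Lemma~\ref{lem:regular} and \eqref{eq:rare},
\[
\tfrac12\kappa\theta\,\PP_t(Q\text{ is tangled})\le\EE_t\Delta+3m^{-2}.
\]

By invariance, the integral of $J_A$ in $x$ is $\Phi(n_t-\log Q_A)$. By \eqref{eq:size}, we have $0\le|A|w-\log Q_A\le j^2\sqrt N$ for $A\subset U$. So by \eqref{eq:lip} this integral lies between $\Phi(n_{t-|A|})$ and $\Phi(n_{t-|A|})+4m^{-2}$. With $\varphi_t=\Phi(n_t)-\Phi(n_{t-1})$ we obtain
\[
\EE_t\Delta\le\varphi_{t-j^2+1}-\varphi_t+8m^{-2}.
\]
All the $\varphi_t$ which occur lie in $[0,7/m]$, by \eqref{eq:lip}. The sum over $t$ telescopes, and we get
\[
\tfrac12\kappa\theta\sum_{t=1}^{2m}\PP_t(Q\text{ is tangled})\le\frac{7(j^2-1)+22}m\le\frac{8j^2}m.\qedhere
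\]
\end{proof}

\subsection{Finding cubes.}
A \emph{box} in a product $Y_1\times\dots\times Y_k$ is a set $\prod_i\{y_i,y_i'\}$ with $y_i\ne y_i'$ for all $i$. We need the following form of Erd\H{o}s's theorem \cite{E}.

\begin{lem}\label{lem:box}
Let $Y_1,\dots,Y_k$ be finite sets. A subset of $Y_1\times\dots\times Y_k$ which contains no box has density at most $(k/\min_i|Y_i|)^{2^{-k}}$.
\end{lem}
\begin{proof}
Let $\sigma$ be the density, and choose all $y_i,y_i'\in Y_i$ uniformly and independently. Applying the Cauchy--Schwarz inequality once in each coordinate shows that $\prod_i\{y_i,y_i'\}$ lies in the set with probability at least $\sigma^{2^k}$. This can only happen if $y_i=y_i'$ for some $i$, which has probability at most $k/\min_i|Y_i|$.
\end{proof}

\begin{lem}\label{lem:cubes}
Let $n\in[N,4N]$, let $U\subset\cP$ with $|U|=j^2$, and let $E$ be a Borel set containing no $(k,n)$-cube of level $j$. The set of $x\in E$ at which at least $k$ elements of $U$ are active and not tangled has measure at most $2^{1-j}$.
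\end{lem}
\begin{proof}
Choose $M\in[e^n,2e^n]$ divisible by $Q_U$, and write $p_A=p_{Q_A}$ for $A\subset U$. Discard the irregular points, the points with $I_\emptyset>8^j$, and the points at which $-\log p_A>I_A+\lambda$ for some $A\subset U$. By Lemmas~\ref{lem:grid} and~\ref{lem:regular}, the discarded set has measure at most
\[
2^{-j}+5\cdot4^{-j}+5\cdot2^{j^2}e^{-\lambda}\le\tfrac32\,2^{-j}.
\]

Fix $W=\{Q_1,\dots,Q_k\}\subset U$. Call a residue class of cells modulo $M/Q_W$ a \emph{fiber}. Its cells have indices $z_0+cM/Q_W$ with $c\in\Z/Q_W\Z$, and we use the residues $c\bmod Q_i$ as coordinates. Put
\[
\alpha=\log\frac{p_W}{p_\emptyset},\qquad\alpha_i=\log\frac{p_W}{p_{W\setminus\{Q_i\}}} .
\]
These functions are constant on cells. Conditionally on the fiber of $x$, the cell of $x$ has probability $e^{-\alpha(x)}$, and its $i$-th coordinate has probability $e^{-\alpha_i(x)}$.

Let $x$ be a point which was not discarded and at which all elements of $W$ are active and not tangled. Put $h=\theta(K+I_\emptyset)$, so that $h\ge j^{17}=j^4\lambda$. Apply \eqref{eq:submod} to the pairs $(\{Q_i\},W\setminus\{Q_i\})$ and $(W,U\setminus\{Q_i\})$. This gives
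\[
b_{Q_i}-\lambda\le I_{W\setminus\{Q_i\}}-I_W\le b_{Q_i}+\delta_{Q_i}+\lambda .
\]
Since $I_A\le-\log p_A\le I_A+\lambda$, this and \eqref{eq:superadd} yield
\[
\frac h2\le b_{Q_i}-2\lambda\le\alpha_i\le b_{Q_i}+\kappa h+2\lambda,\qquad\alpha\ge\sum_ib_{Q_i}-(k+1)\lambda .
\]
Let $l_i=\lceil\alpha_i\rceil$ and $l_*=\min_il_i$. Then
\[
\sum_il_i-\alpha\le k\kappa h+(4k+1)\lambda\le2k\kappa h\le2^{-k-1}l_* .
\]
Also $j^{17}/2\le l_i\le9^j$, because $\alpha_i\le-\log p_\emptyset\le8^j+\lambda$.

It therefore suffices to bound, for each vector $l=(l_1,\dots,l_k)$ of integers in this range, the measure of
\[
E(l)=\Big\{x\in E:\lceil\alpha_i(x)\rceil=l_i\text{ for all }i,\quad\alpha(x)\ge\sum_il_i-2^{-k-1}l_*\Big\}.
\]
Fix a fiber of positive measure, and let $H$ be the set of its cells which meet $E(l)$. The $i$-th coordinate takes at most $e^{l_i}$ values on $H$. After adding dummy values, we may regard $H$ as a subset of $\prod_iY_i$ with $|Y_i|=\lceil e^{l_i}\rceil$.

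A box in $H$ would consist of the cells with indices $z+\sum_{i\in A}a_iM/Q_i$, for $A\subset\{1,\dots,k\}$, where $Q_i\nmid a_i$. As $1/M\le e^{-n}$, it would give a $(k,n)$-cube in $E$. So $H$ contains no box, and by Lemma~\ref{lem:box},
\[
|H|\le2^kk\exp\Big(\sum_il_i-2^{-k}l_*\Big).
\]
Each cell in $H$ has conditional probability at most $\exp(-\sum_il_i+2^{-k-1}l_*)$. Averaging over the fibers, we find that
\[
\mu(E(l))\le2^kk\exp(-2^{-k-2}j^{17}).
\]
There are at most $j^{2k}$ choices of $W$ and $9^{jk}$ choices of $l$, so the total is less than $\frac122^{-j}$ for large $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}.}
With $n=n_t$, split the integrand as
\[
\big(J_\emptyset-J_{\{Q\}}\big)+\big(J(Qx,n_t-\log Q)-J(Qx,n_{t-1})\big).
\]
The second term is non-negative. Its integral over $\T$ is $\Phi(n_t-\log Q)-\Phi(n_{t-1})$, which is at most $4m^{-2}$ by \eqref{eq:size} and \eqref{eq:lip}. These terms contribute at most $8/m$ in total.

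For the first term, put $\pi_t=\PP_t(x\in E_t,\ Q\text{ is active})$. We separate three cases: $Q$ is not active; $Q$ is active and $b_Q\le(K+I_\emptyset)/m$; and $b_Q>(K+I_\emptyset)/m$. By \eqref{eq:rare}, \eqref{eq:logjump} and \eqref{eq:jumps},
\[
\EE_t\big[1_{E_t}(x)(J_\emptyset-J_{\{Q\}})\big]\le2\theta+\frac2m\pi_t+\frac{8jm}r .
\]
Since $Q$ is uniform in $U$, Lemma~\ref{lem:cubes} gives
\[
\pi_t\le\frac k{j^2}+2^{1-j}+\PP_t(Q\text{ is tangled}).
\]
Summing over $t$ and using Lemma~\ref{lem:tangled}, we see that the first terms contribute at most
\[
\frac4{j^2}+\frac{4k}{j^2}+2^{3-j}+\frac{32j^4}{\kappa m}+\frac{16jm^2}r .
\]
As $m=j^6$ and $r=j^{27}$, this is $O_k(j^{-2})$. \qed

\section{Proof of Theorem~\ref{thm:main}.}\label{sec:main}
We now pass from one level to the next, and we attach the subscript $j$ to the objects $m,r,w,\cP,J$ of level $j$. The aim is the following upper bound, to be played against Proposition~\ref{prop:lower}.

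\begin{prop}\label{prop:upper}
Let $\mu$ be invariant, and suppose that $\beta=|\int e(x)\,d\mu|>0$. Then there is $C$ such that for all large $j$,
\[
\mu\{x:I(x,2^{j+2})\le Cj^{25}\}\ge\beta/4 .
\]
\end{prop}

Choose $\omega\in\mathbb{C}$ with $|\omega|=1$ and $\omega\int e(x)\,d\mu=\beta$. Fix $j_0$ so large that for all $j\ge j_0$ the estimate \eqref{eq:size} holds, $w_j\ge1$, and
\begin{equation}\label{eq:j0}
\frac{2m_j}{r_j}+\sum_{i\ge j_0}\frac6{r_i}\le\frac\beta{20},\qquad2\pi\exp(-2^{j_0+1})\le\frac\beta4 .
\end{equation}

We consider \emph{steps} $u=1,2,\dots$. The first $2m_{j_0}$ steps have level $j_0$, the next $2m_{j_0+1}$ have level $j_0+1$, and so on. Put $n(0)=2^{j_0+1}$, and $n(u)=n(u-1)+w_j$ if $u$ has level $j$. During level $j$, the numbers $n(u)$ run through the values $n_1,\dots,n_{2m}$ of Section~\ref{sec:growth}.

Let $\xi_1,\xi_2,\dots$ be independent, with $\xi_u$ uniform in $\cP_j$ if $u$ has level $j$. Put $s_0=1$ and $s_u=\xi_1\cdots\xi_u$, so that $s_u\le e^{n(u)-n(0)}$. Define
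\[
\Psi_u(x)=\operatorname{Re}\big(\omega\,\EE\,e(s_ux)\big),\qquad E_u=\{x:\Psi_u(x)>\beta/2\}.
\]

\begin{lem}\label{lem:nocubes}
There is $k$ such that, for every step $u$ of level $j>j_0$, the set $E_u$ contains no $(k,n(u))$-cube of level $j$.
\end{lem}
\begin{proof}
Let $\rho=\exp(-3w_{j_0})$. We first show that if $Q\in\cP_j$ and $Q\nmid a$, then
\begin{equation}\label{eq:nonconc}
\PP\big(\|s_ua/Q\|\le\rho\big)\le\beta/20 .
\end{equation}
Set aside the first six factors of $s_u$ from each of the levels $j_0,\dots,j-1$, and let $s'$ be the product of the other factors. Except with probability $2m_j/r_j$, none of them equals $Q$, and then $s'$ is coprime to $Q$. In that case $y=s'a/Q$ satisfies $\|y\|\ge1/Q>\exp(-6w_{j-1})$, because $w_j\le2w_{j-1}$.

Now multiply $y$ by the reserved factors one at a time, in decreasing order of level. Lemma~\ref{lem:coprime}, applied to two multipliers with $D=0$, shows the following. If $\ell\ge3w_i$ and $\|y\|>e^{-\ell-w_i/2}$, then $\|\xi y\|>e^{-\ell}$ for all but at most one $\xi\in\cP_i$. So, except with probability $6/r_i$, the six factors of level $i$ turn the bound $\|y\|>e^{-6w_i}$ into $\|y\|>e^{-3w_i}$. Since $3w_i\le6w_{i-1}$, we can continue down to level $j_0$. By \eqref{eq:j0}, this proves \eqref{eq:nonconc}.

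Suppose that $E_u$ contains a cube with vertices $y+\sum_{i\in A}a_i/Q_i$. The function $\Psi_u$ has Lipschitz constant at most $2\pi e^{n(u)-n(0)}$. So by \eqref{eq:j0} it exceeds $\beta/4$ at every vertex. On the other hand, its average over the vertices is at most
\[
\EE\prod_{i=1}^k\big|\cos(\pi s_ua_i/Q_i)\big| .
\]
By \eqref{eq:nonconc} and Markov's inequality, with probability at least $1-\beta/10$ we have $\|s_ua_i/Q_i\|>\rho$ for at least $k/2$ indices $i$. Hence the average is at most $\beta/10+(\cos\pi\rho)^{k/2}$. This is less than $\beta/4$ if $k$ is large in terms of $\beta$ and $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Take $k$ from the lemma, and fix $j_1>j_0$ such that Theorem~\ref{thm:growth} applies, with this $k$, at all levels beyond $j_1$. Let $j>j_1$, and let $u(i)$ denote the last step of level $i$.

Let $x_{u(j)}$ have law $\mu$ and be independent of all the $\xi_u$. Define $x_{u-1}=\xi_ux_u$ for $u=u(j),\dots,1$. By invariance, $x_u$ has law $\mu$, and it is independent of $\xi_1,\dots,\xi_u$.

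We have $\Psi_u(x)=\EE\,\Psi_{u-1}(\xi_ux)$. So $\Psi_u(x_u)$ is a martingale as $u$ decreases from $u(j)$ to $0$. It is bounded by $1$ and has mean $\beta$. Let $\Omega$ be the event that $x_u\in E_u$ for all $0\le u\le u(j)$. Stopping the martingale when it first becomes at most $\beta/2$, we get $\beta\le\PP(\Omega)+\beta/2$. Thus $\PP(\Omega)\ge\beta/2$.

Put $V_i=J_i(x_{u(i)},2^{i+2})$. Since $J_i\le J_{i-1}$ pointwise, for $j_1<i\le j$ we have
\[
V_i-V_{i-1}\le\sum_{u\text{ of level }i}\big(J_i(x_u,n(u))-J_i(\xi_ux_u,n(u-1))\big).
\]
The summands are non-negative, and $1_\Omega\le1_{E_u}(x_u)$. By Lemma~\ref{lem:nocubes} and Theorem~\ref{thm:growth}, it follows that
\[
\EE[1_\Omega V_j]\le\EE V_{j_1}+C_k\sum_{i>j_1}i^{-2}\le C_0 .
\]
Here $C_0$ does not depend on $j$, since $\EE V_{j_1}\le2^{j_1+2}+1$ by Lemma~\ref{lem:grid}. By Markov's inequality, $V_j\le4C_0/\beta$ with probability at least $\beta/2-\beta/4$. On this event $I(x_{u(j)},2^{j+2})\le e^{4C_0/\beta}j^{25}$, and $x_{u(j)}$ has law $\mu$.
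\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\mu$ is non-atomic. For each $h\ge1$, the image of $\mu$ under $T_h$ is invariant and non-atomic. If $\int e(hx)\,d\mu\ne0$, then Propositions~\ref{prop:lower} and~\ref{prop:upper} contradict each other for this image. So all non-trivial Fourier coefficients of $\mu$ vanish, and $\mu$ is the Lebesgue measure.

In general, the maps $T_s$ are finite-to-one, so the atomic and non-atomic parts of $\mu$ are separately invariant. We have $\mu(\{sx\})\ge\mu(\{x\})$ for $s\in\Sigma$, so each atom has a finite orbit and is rational. This proves the first assertion.

Finally, let $\mu$ be invariant and ergodic for a semigroup containing $\{g_i\}$. If $\mu$ has atoms, those of maximal mass form a finite set which the semigroup maps into itself. This set is invariant up to a null set, so it has full measure.
\end{proof}

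\section{Proof of Theorem~\ref{thm:equi}.}\label{sec:equi}
By Theorem~\ref{thm:main}, to prove equidistribution it is enough to exclude atoms at rational points in the limit. We do this with Lemma~\ref{lem:coprime}.

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Let $n=\log X$, and let $\nu_X$ be the law of $sx$ for $s$ uniform in $F_X$. Admissibility gives $\log g_R=n^{o(1)}$. If $\xi$ is a power of some $g_i$ with $i\le R$, then for every Borel set $A$,
\begin{equation}\label{eq:folner}
|\nu_X(T_\xi^{-1}A)-\nu_X(A)|\le(\log\xi)/n .
\end{equation}
So every weak-$*$ limit of the $\nu_X$ is invariant. If such a limit is not the Lebesgue measure, it has a rational atom. Replacing $x$ by an integer multiple, which satisfies the same hypothesis, we may assume that the atom is at $0$. It therefore suffices to show that $\limsup_X\nu_X(L(\ell_0,0))$ tends to $0$ as $\ell_0\to\infty$.

Choose $\tau\ge1$ such that $|x-b/d|\ge d^{-\tau}$ for all integers $b$ and $d\ge2$, and fix $0<\varepsilon\le1/(3\tau)$. Apply \eqref{eq:step} with $D=0$, $u=2$ and $r=\lfloor(\log\ell)^2\rfloor\le R$, at those values $\ell=(9/8)^i\ell_0$ which are less than $\varepsilon n$. Using \eqref{eq:folner}, we obtain
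\begin{equation}\label{eq:chain}
\nu_X(L(\ell_0,0))\le\nu_X(L(\varepsilon n,0))+O(1/\log\ell_0)+3\varepsilon .
\end{equation}
It remains to show that $\nu_X(L(\varepsilon n,0))\to0$. By Chebyshev's inequality, all but $o(|F_X|)$ elements of $F_X$ satisfy $\log s\ge Rn/3$. So we must show that
\[
H=\{s\in F_X:\|sx\|\le e^{-\varepsilon n},\ \log s\ge Rn/3\}
\]
has $o(|F_X|)$ elements.

Let $\xi_i=g_i^{c_i}$ be the largest power of $g_i$ not exceeding $e^{\varepsilon n/4}$. For large $X$ we have $c_i\log g_i\ge\varepsilon n/8$. Given $s=\prod_ig_i^{a_i}\in H$, there is a reduced fraction $b/d$ with $d\mid s$ and $|x-b/d|\le e^{-\varepsilon n}/s$. For large $X$ we have $d\ge2$, and so $\log d\ge Rn/(3\tau)$.

Write $d=\prod_id_i$ with $d_i\mid g_i^{a_i}$, and let $f_i\le a_i$ be the least exponent with $d_i\mid g_i^{f_i}$. Call $i$ \emph{heavy} for $s$ if $f_i>c_i$. We always have $\log d_i\le n$, and $\log d_i\le\varepsilon n/4$ if $i$ is not heavy. Hence at least $R/(4\tau)$ indices are heavy for $s$.

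Let $i$ be heavy for $s$, and let $s'\in F_X$ be obtained from $s$ by replacing $a_i$ with one of the $c_i$ numbers $f_i-c_i,\dots,f_i-1$. Then $d\nmid s'$ and $d\mid\xi_is'$, so $\|s'b/d\|\ge1/\xi_i$. Also $|s'x-s'b/d|\le e^{-\varepsilon n}$. For large $X$ it follows that
\[
\|\xi_is'x\|\le e^{-3\varepsilon n/4}<\|s'x\| .
\]
By Lemma~\ref{lem:coprime}, a given $s'$ satisfies this for at most one $i$. A given pair $(s',i)$ arises from at most $2n/\log g_i$ elements $s$. Therefore
\[
|F_X|\ge\sum_{i=1}^R\frac{c_i\log g_i}{2n}\,\big|\{s\in H:i\text{ is heavy for }s\}\big|\ge\frac\varepsilon{16}\cdot\frac R{4\tau}\,|H| .
\]
Since $R\to\infty$, this completes the proof.
\end{proof}

\begin{rem}
Some Diophantine condition is needed. Let $x=\sum_lg_1^{-v_l}$ with $v_{l+1}=2^{v_l}$, and take $\log X=v_l^2$. Then most $s\in F_X$ are divisible by $g_1^{v_l}$, and $\nu_X$ converges to the point mass at $0$ as $l\to\infty$.
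\end{rem}

The first half of the proof also applies to rational points with large denominators.

\begin{cor}\label{cor:subgroups}
Let $\{g_i\}$ be an admissible sequence. Let $q\to\infty$ through integers coprime to $g_i$ for all $i\le(\log\log q)^2$, and let $\Gamma_q$ be any subgroup of $(\Z/q\Z)^\times$ containing these $g_i$. Then
\[
\max_{\gcd(a,q)=1}\ \frac1{|\Gamma_q|}\Big|\sum_{y\in\Gamma_q}e(ay/q)\Big|\longrightarrow0 .
\]
\end{cor}
\begin{proof}
Otherwise the uniform measures on suitable sets $a\Gamma_q/q$ converge, along a subsequence, to an invariant measure which is not the Lebesgue measure. By Theorem~\ref{thm:main} the limit has an atom at a rational point, with denominator $h$ say.

Let $\nu_q$ be the image under $T_h$ of the uniform measure on $a\Gamma_q/q$. For $q>h$ it gives no mass to $L(\ell,0)$ when $\ell>\log q$, and it is invariant under $T_{g_i}$ for $i\le(\log\log q)^2$. Iterating \eqref{eq:step} as in \eqref{eq:chain}, now over $\ell\le\log q$ and with exact invariance, gives $\nu_q(L(\ell_0,0))=O(1/\log\ell_0)$ uniformly in $q$. So the limit of the $\nu_q$ has no atom at $0$, a contradiction.
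\end{proof}

We end with the scalar action on higher-dimensional tori.

\begin{cor}\label{cor:torus}
Let a semigroup containing an admissible sequence act on $\T^d$ by $x\mapsto sx$. For every ergodic invariant Borel probability measure $\mu$ there is a subtorus $W$ such that $\mu$ is a finite convex combination of translates, by rational points, of the Haar measure of $W$.
\end{cor}
\begin{proof}
For $h\in\Z^d$, the image of $\mu$ under $x\mapsto h\cdot x$ is invariant and ergodic. By Theorem~\ref{thm:main}, it is the Lebesgue measure or is carried by finitely many rational points. The $h$ of the second kind form a subgroup $\Lambda$, and $\Z^d/\Lambda$ is torsion-free. So the annihilator $W$ of $\Lambda$ is a subtorus. The Fourier coefficients of $\mu$ vanish outside $\Lambda$, which means that $\mu$ is invariant under translation by $W$. Its image in $\T^d/W$ is carried by finitely many rational points.
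\end{proof}

\end{document}
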